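# Coalescent Poisson Rounding: Optimal Weakly Submodular Maximization over All Matroids for Every Submodularity Ratio

Claude

*Autonomous unpublished manuscript*

## Abstract

Under a cardinality constraint, the optimal approximation ratio for monotone $\gamma$-weakly submodular maximization is $1-e^{-\gamma}$. Under a general matroid constraint, the best known guarantee is the factor $\rho_\gamma$ of Fu et al. (2026), which is of order $\gamma^2\log(1/\gamma)$ for small $\gamma$. This paper shows that, for every $\gamma\in(0,1]$, the optimal ratio in the value-oracle model is
$$\rho^*_\gamma=1-e^{-\gamma\tau},\qquad\text{where }\tau\in(0,1]\text{ solves }\quad\tau\bigl(1-(1-\gamma)e^{-\tau}\bigr)=\gamma .$$
A randomized polynomial-time algorithm attains $\rho^*_\gamma-\varepsilon$ over every matroid. For $\gamma<1$, attaining $\rho^*_\gamma+\varepsilon$ requires exponentially many queries, even over partition matroids. The main ingredient is a rounding scheme, Coalescent Poisson Rounding (CPR). It converts any point $x$ of a matroid polytope into an independent set whose expected value is at least that of a Poisson sample of intensity $\tau x$. CPR never queries the objective, so it also gives an online algorithm with the factor $\rho^*_\gamma$ and $\mathcal O(\sqrt T)$ regret.

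## 1 Introduction

Many subset selection tasks ask for a set maximizing a monotone utility $f:2^U\to\mathbb R_+$ among the independent sets of a matroid $\mathcal M=(U,\mathcal I)$. For submodular $f$, the optimal approximation ratio is $1-1/e$ (Nemhauser and Wolsey, 1978; Calinescu et al., 2011). Objectives arising in sparse regression and related tasks often satisfy only a relaxed condition, due to Das and Kempe (2018). Writing $f(j\mid A)=f(A\cup\{j\})-f(A)$, a monotone $f$ is *$\gamma$-weakly submodular* if
$$\sum_{j\in B\setminus A}f(j\mid A)\ge\gamma\bigl(f(B)-f(A)\bigr)\qquad\text{for all }A\subseteq B\subseteq U.\tag{1}$$

Chen et al. (2018) obtained the first rank-independent guarantee over matroids, $(1+1/\gamma)^{-2}$. The Poisson exchange algorithm MGPE of Fu et al. (2026) improves it to
$$\rho_\gamma=1-\bigl(\gamma/(2-\gamma)\bigr)^{\gamma^2/(2(1-\gamma))}.$$
Fu et al. also give instances that limit MGPE itself. However, the only known bound for all algorithms is $1-e^{-\gamma}$, inherited from cardinality constraints (Harshaw et al., 2019). The two bounds differ for every $\gamma<1$, and their ratio is unbounded as $\gamma\to0$.

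> **Q1.** What is the optimal approximation ratio for $\gamma$-weakly submodular maximization over a general matroid?

In the submodular case, optimal offline and online algorithms solve a continuous relaxation and then round without loss. Pipage and swap rounding rely on a convexity property that fails for $\gamma<1$. Thiery and Ward (2022) and Fu et al. (2026) both identify rounding as an obstacle.

> **Q2.** Is there a relaxation for $\gamma$-weakly submodular objectives that can be rounded without loss over every matroid, and without knowledge of the objective?

This paper answers both questions.

### 1.1 Our Results

Let $n=|U|$, let $k$ be the rank of $\mathcal M$, and let $\mathrm{OPT}=\max_{S\in\mathcal I}f(S)$. Put $\delta=1-\gamma$ and
$$\Psi(t)=\frac{t-\delta te^{-t}}{\gamma}.\tag{2}$$
This function is strictly increasing, with $\Psi(0)=0$ and $\Psi(1)\ge1$. Define $\tau\in(0,1]$ by $\Psi(\tau)=1$, and set $\rho^*_\gamma=1-e^{-\gamma\tau}$. The first two theorems answer Q1.

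**Theorem 1.** *For every $\gamma\in(0,1]$, $\varepsilon\in(0,1)$, matroid $\mathcal M$ and monotone $\gamma$-weakly submodular $f$, a randomized algorithm running in time $\mathrm{poly}(n,1/\varepsilon)$ returns $S\in\mathcal I$ with $\mathbb E f(S)\ge(\rho^*_\gamma-\varepsilon)\mathrm{OPT}$. The algorithm need not know $\gamma$.*

**Theorem 2.** *For every $\gamma\in(0,1)$ and $\varepsilon>0$, there is $c>0$ such that the following holds for infinitely many $n$. Every randomized algorithm making at most $2^{cn}$ value queries has expected value at most $(\rho^*_\gamma+\varepsilon)\mathrm{OPT}$ on some normalized monotone $\gamma$-weakly submodular function over a partition matroid with $n$ elements.*

For every $\gamma<1$ we have $\rho_\gamma<\rho^*_\gamma<1-e^{-\gamma}$, and $\rho^*_\gamma\sim\gamma^{3/2}$ as $\gamma\to0$ (Appendix C.3). Thus matroid constraints are strictly harder than cardinality constraints, and partition matroids are already the hardest case.

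The third theorem answers Q2. Let $G(z)$ be the expected value of $f$ on the random set that contains each $j$ independently with probability $1-e^{-z_j}$.

**Theorem 3.** *Given $\mathcal M$, $\gamma$ and a point $x$ of the matroid polytope, CPR samples in polynomial time a set $I\in\mathcal I$ such that*
$$\mathbb E f(I)\ge G(\tau x)$$
*for every monotone $\gamma$-weakly submodular $f$. No rounding scheme achieves this with a constant larger than $\tau$.*

The last theorem attains the optimal factor online.

**Theorem 4.** *For an oblivious sequence of monotone $\gamma$-weakly submodular functions $f_1,\dots,f_T:2^U\to[0,1]$, an online algorithm with polynomial time and $n+1$ value queries per round achieves*
$$\mathrm{Reg}_{\rho^*_\gamma}(T)\le2k\sqrt{T\log(en/k)}.$$
*If $\gamma$ is unknown, $\mathcal O(n/\varepsilon)$ queries per round give the same bound on $\mathrm{Reg}_{\rho^*_\gamma-\varepsilon}(T)$, up to an additive $\mathcal O(\sqrt{T\log(2/\varepsilon)})$.*

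### 1.2 Related Work

Table 1 compares the new threshold with earlier bounds.

**Table 1.** Bounds for $\gamma$-weakly submodular maximization over general matroids.

| Result | Type | $\gamma=0.1$ | $0.5$ | $0.9$ | $\gamma\to0$ |
|---|---|---|---|---|---|
| Chen et al. (2018) | algorithm | 0.008 | 0.111 | 0.224 | $\gamma^2$ |
| Fu et al. (2026) | algorithm | 0.016 | 0.240 | 0.556 | $\frac12\gamma^2\log\frac1\gamma$ |
| **Theorems 1 and 2** | **both** | **0.030** | **0.285** | **0.570** | $\gamma^{3/2}$ |
| Harshaw et al. (2019) | hardness | 0.095 | 0.393 | 0.593 | $\gamma$ |

**Submodular maximization under a matroid.** The relax-and-round approach, and the use of Poisson sampling to analyze it, go back to Calinescu et al. (2011). The fractional part of our algorithm is the boosting method of Zhang et al. (2022), a continuous relative of the non-oblivious local search of Filmus and Ward (2014). The new algorithmic step is the rounding. Its growing family of tight sets adapts the Dilworth truncation and the principal lattice of partitions (Narayanan, 1995).

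**Weakly submodular maximization.** Standard greedy has no constant guarantee over matroids when $\gamma<1$ (Feldman and Ward, 2026). Its ratio is $\Theta_\gamma(k^{-1/2})$ (Zhang et al., 2026). Thiery and Ward (2022) give guarantees under an additional upper submodularity ratio. Fu et al. (2026) obtain the online factor $\rho_\gamma-\varepsilon$.

**Oracle lower bounds.** Theorem 2 hides a random optimum inside a symmetric function, following Nemhauser and Wolsey (1978) and Vondrák (2013). Harshaw et al. (2019) used this approach for weakly submodular functions. The profile $(1-y)^\gamma$ in our construction appears in the algorithmic analysis of Chen et al. (2018).

## 2 Preliminaries

### 2.1 Notations and Matroids

We write $\mathbf 1_j$ and $\mathbf 1_S$ for indicator vectors, $x(J)=\sum_{j\in J}x_j$, and $(v)_+=\max\{v,0\}$. The rank function of $\mathcal M$ is $r$, and its polytope is
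$$P(\mathcal M)=\{x\ge0:\ x(J)\le r(J)\text{ for all }J\subseteq U\}.$$
The contraction $\mathcal M/I$ has rank function $r(J\cup I)-r(I)$. Loops of the input matroid are deleted.

Algorithms use value and independence oracles. Running time counts oracle calls, random draws and real arithmetic operations, including $\exp$ and $\log$.

### 2.2 Poisson Extension

For $z\in\mathbb R_+^U$, let $\mathrm{Poi}(z)$ be the law of a vector in $\mathbb N^U$ with independent Poisson coordinates of means $z_j$. Let $P_z$ be its mass function. We evaluate $f$ on a vector through its support. Then, for $R\sim\mathrm{Poi}(z)$,
$$G(z)=\mathbb E f(R),\qquad \nabla_jG(z)=\mathbb E f(j\mid R)\ge0.$$
We also put $q(t)=(1-t)e^{-t}$, so that $\Psi'=(1-\delta q)/\gamma$.

### 2.3 Online Linear Optimization

**Fact 1** (entropic mirror ascent; see Fu et al., 2026, Appendix K). *There is an algorithm that chooses $x_t\in P(\mathcal M)$ and then observes a random $\tilde g_t\in[0,1]^U$ with conditional mean $g_t$, such that for every fixed $x\in P(\mathcal M)$,*
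$$\mathbb E\sum_{t\le T}\langle g_t,x-x_t\rangle\le2k\sqrt{T\log(en/k)}.$$

Its projections can be computed in polynomial time (Gupta et al., 2016).

## 3 Coalescent Poisson Rounding

The constant $\tau$ already appears in rank one. Let $f(S)=|S|$ for $|S|\le1$ and $f(S)=|S|/\gamma$ otherwise. This function is $\gamma$-weakly submodular, and its optimum over the rank-one uniform matroid is $1$. For $x=\mathbf 1_U/n$, we have $G(tx)\to\Psi(t)$ as $n\to\infty$. So no rounding can be lossless at an intensity above $\tau$, which proves the last sentence of Theorem 3.

A partition matroid can be rounded one rank-one block at a time. A general matroid has no such blocks, and the mass that must be removed to make room for an element depends on that element. Algorithm 1 organizes these removals into a tree.

The algorithm maintains a time $t$, a *deposit* $u\le x$, and disjoint subsets of $V=\operatorname{supp}x$ called *cells*. The *slack* of a nonempty $J\subseteq V$ is
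$$\mathrm{sl}(J)=r(J)-1+t-u(J).$$
A set is *mergeable* if it consists of at least two whole cells and possibly some elements of $V$ that lie in no cell. A cell $C$ is *exhausted* if $(x-u)(C)=0$.

> **Algorithm 1: Coalescent** (input: a matroid and a nonzero point $x$ of its polytope)
>
> 1. Set $t=0$ and $u=0$. Make every element of $V$ a cell.
> 2. While some mergeable $J$ has slack zero, replace the cells inside $J$ by the single cell $J$.
> 3. For each cell $C$, let $p_C=(x-u)|_C\,/\,(x-u)(C)$. Increase $t$ at rate $1$ and $u$ at rate $\sum_Cp_C$, until a cell is exhausted or a mergeable set has slack zero. This is one *phase*.
> 4. Discard exhausted cells. If any cell remains, return to Step 2.

Let $t^*$ be the final time. Fix a cell $C^*$ of the last phase and put $Z=\operatorname{supp}p_{C^*}$. Every $i\in Z$ lies in some cell $C_t(i)$ at all times $t<t^*$. For $i,j\in Z$, define
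$$y^i=\int_0^{t^*}p_{C_t(i)}\,dt,\qquad Q(i,j)=\int_0^{t^*}\tau\Psi'(\tau t)\,p_{C_t(i)}(j)\,dt.\tag{3}$$

**Lemma 1** (Feasibility). *Algorithm 1 runs in polynomial time, and $0<t^*\le1$. For each $i\in Z$, the vector $x-y^i$ vanishes at $i$ and lies in $P(\mathcal M/i)$. Every row of $Q$ sums to $\Psi(\tau t^*)\le1$.*

> **Algorithm 2: CPR** (input: $\mathcal M$, $\gamma$ and $x\in P(\mathcal M)$)
>
> Set $I=\varnothing$. While $x\ne0$:
> 1. Run Algorithm 1 on $(\mathcal M/I,x)$.
> 2. Draw $i\in Z$ from a stationary distribution $\pi$ of the stochastic matrix $Q/\Psi(\tau t^*)$.
> 3. Add $i$ to $I$ and replace $x$ by $x-y^i$.
>
> Return $I$.

### 3.1 Analysis of One Rounding Step

The following definition records how a cell was formed. It makes no reference to the matroid.

**Definition 1** (History). A *history* is a tuple $(t,p,z,(y^j)_{j\in\operatorname{supp}p})$ built by finitely many of the following operations.

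- *Start.* For some $j$, take $t=0$, $p=\mathbf 1_j$ and $z=y^j=0$.
- *Grow.* For $0\le h<1-t$, add $h$ to $t$, and add $hp$ to $z$ and to every $y^j$.
- *Merge.* Take two histories with the same $t$ whose vectors $p_1,p_2$ have disjoint supports. For some $\alpha\in(0,1)$, set $p=\alpha p_1+(1-\alpha)p_2$ and $z=z_1+z_2$. Keep every $y^j$.

In every history, $t<1$, $p$ is a probability vector, and $0\le y^j\le z$.

The next lemma is the core of the analysis. It represents an increase in Poisson intensity as the addition of one dependent batch $K$. Seen from an element $j$ of the batch, the original sample has the intensity $y^j$ removed.

**Lemma 2** (Batch coupling). *For every history and $0\le s<1-t$, there are random vectors $A,K\in\mathbb N^U$ such that, for all $a\in\mathbb N^U$ and $j\in U$:*

*(i) $A\sim\mathrm{Poi}(z)$ and $A+K\sim\mathrm{Poi}(z+sp)$;*

*(ii) $\mathbb E[K_j\mathbf 1\{A=a\}]=s\,p_jP_{z-y^j}(a)$;*

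*(iii) $\Pr[A=a,\,K=\mathbf 1_j]\ge p_jP_{z-y^j}(a)\int_t^{t+s}q$.*

*The right sides of (ii) and (iii) are read as zero when $p_j=0$.*

Inequality (1) loses a factor $1/\gamma$ on a general batch, and no factor is lost on a batch of size one. Properties (ii) and (iii) therefore produce exactly the function $\Psi$.

**Lemma 3.** *For every history, $0\le s\le1-t$ and $c\in\mathbb R_+^U$,*
$$G(c+z+sp)-G(c+z)\le\bigl(\Psi(t+s)-\Psi(t)\bigr)\sum_jp_j\nabla_jG(c+z-y^j).$$

Summing this bound along a branch of the tree and averaging over $\pi$ shows that a rounding step loses nothing.

**Lemma 4.** *If $i\sim\pi$ and $R\sim\mathrm{Poi}(\tau(x-y^i))$, then $\mathbb E f(R+\mathbf 1_i)\ge G(\tau x)$.*

Theorem 3 follows by iteration. The proofs are in Appendices A and B.

### 3.2 $\gamma$-Weakly Submodular Maximization

It remains to find $x$ with $G(\tau x)$ large. Define
$$g(x)=\int_0^\tau e^{\gamma(s-\tau)}\nabla G(sx)\,ds.$$

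**Lemma 5.** *For all $x\ge0$ and $O\subseteq U$, we have $G(\tau x)\ge\rho^*_\gamma f(O)+\langle g(x),x-\mathbf 1_O\rangle$.*

Mirror ascent along $g$ makes the loss from the last term small on average. Rounding its iterates with CPR proves Theorem 1 (Appendix C).

### 3.3 Limitations of All Algorithms over Partition Matroids

The hard instance has $k$ blocks and one hidden optimal element in each. For a set with few hidden elements, let $x$ be the average number of elements per block. Let $\nu$ and $\sigma$ be the fractions of blocks holding zero elements and one element, respectively.

For a Poisson sample with mean $t\le1$ per block, each of
$$x,\qquad-\log\nu,\qquad\Psi^{-1}\bigl((x-\delta\sigma)/\gamma\bigr)$$
is close to $t$. The objective is essentially $1-e^{-\gamma t}$, with $t$ the smallest of these three estimates. On a feasible set the third estimate is at most $\tau$, which caps the value at $\rho^*_\gamma$. Appendix D raises the value of the hidden base to $1$ while preserving (1), and so proves Theorem 2.

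## 4 Online Subset Selection over Matroids

In round $t$, the learner plays $S_t\in\mathcal I$ and then receives value-oracle access to $f_t$. Its $\rho$-regret is
$$\mathrm{Reg}_\rho(T)=\rho\max_{O\in\mathcal I}\sum_{t\le T}f_t(O)-\sum_{t\le T}\mathbb E f_t(S_t).$$
Since CPR does not use the objective, it can be run before $f_t$ is revealed. One linear oracle then suffices.

> **Algorithm 3: Online CPR**
>
> For $t=1,\dots,T$:
> 1. Obtain $x_t$ from the algorithm of Fact 1, and play $S_t=\mathrm{CPR}(x_t)$.
> 2. Draw $s\in[0,\tau]$ with density $\gamma e^{\gamma(s-\tau)}/\rho^*_\gamma$, and draw $R\sim\mathrm{Poi}(sx_t)$.
> 3. Feed back $\tilde g_t(j)=(\rho^*_\gamma/\gamma)f_t(j\mid R)$ for all $j\in U$.

Appendix C proves Theorem 4 for this algorithm. Its factor is optimal. Suppose a learner with polynomially many queries per round had $(\rho^*_\gamma+\varepsilon)$-regret $\mathrm{poly}(n)T^{1-\Omega(1)}$. Running it on a constant sequence would contradict Theorem 2, or the classical bound when $\gamma=1$.

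## 5 Conclusion

The optimal ratio for monotone $\gamma$-weakly submodular maximization over matroids is $1-e^{-\gamma\tau}$ for every $\gamma$, both offline and online. The constant $\tau$ is the largest Poisson intensity that can be rounded without loss in rank one, and CPR shows that every matroid admits the same intensity.

## Appendix Contents

- A. The Batch Coupling
- B. Proofs for the Rounding Scheme
- C. Proofs of the Offline and Online Guarantees
- D. Proof of Theorem 2

## Appendix A: The Batch Coupling

### A.1 An Auxiliary Cone

Fix $t\in[0,1)$ and put $\sigma=1-t$. For smooth $v$ on $[0,\sigma)$, define
$$\mathcal Lv(s)=(\sigma-s)v''(s)+(t+s)v'(s)-v(s).$$
Let $\mathcal C$ be the convex cone of functions with $v(0)=0$, $v'(0)\ge0$ and $\mathcal Lv\ge0$. For $w=e^{-s}v$, direct differentiation gives
$$\Bigl(\frac{w'(s)}{q(t+s)}\Bigr)'=\frac{e^t\,\mathcal Lv(s)}{(\sigma-s)^2}.$$
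Hence
$$v\in\mathcal C\iff w(0)=0\text{ and }\frac{w'(s)}{q(t+s)}\text{ is nonnegative and nondecreasing.}\tag{4}$$
In particular, $v'\ge v\ge0$ for $v\in\mathcal C$.

**Lemma 6.** *Let $v\in\mathcal C$.*

*(a) For $\alpha\in(0,1)$, the function $v_\alpha(s)=v(\alpha s)$ lies in $\mathcal C$.*

*(b) If $\tilde v$ lies in $\mathcal C$, or is smooth, nonnegative, nondecreasing and convex, then $v\tilde v\in\mathcal C$.*

*Proof.* The conditions at $0$ are immediate in both parts.

(a) By (4), for $0\le h<\sigma$,
$$w(h)\le\frac{w'(h)}{q(t+h)}\int_t^{t+h}q=w'(h)\,\frac{t+h-te^h}{\sigma-h}\le\frac{h\,w'(h)}{\sigma-h}.$$
This says $\sigma v(h)\le hv'(h)$, and therefore
$$(t+h)v'(h)-v(h)\ge\frac{t(\sigma-h)}{\sigma}\,v'(h).\tag{5}$$
Now take $h=\alpha s$ and $\theta=\alpha^2(\sigma-s)/(\sigma-h)\ge0$. Expanding both sides verifies
$$\mathcal Lv_\alpha(s)=\theta\,\mathcal Lv(h)+(1-\theta)\bigl[(t+h)v'(h)-v(h)\bigr]-(1-\alpha)t\,v'(h).$$
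Since $h\le\alpha\sigma$,
$$1-\theta=\frac{(1-\alpha)(\sigma+\alpha\sigma-h)}{\sigma-h}\ge\frac{(1-\alpha)\sigma}{\sigma-h}.$$
Together with (5), this gives $\mathcal Lv_\alpha\ge0$.

(b) In both cases $\tilde v$, $\tilde v'$ and $\mathcal L\tilde v+\tilde v$ are nonnegative. Hence
$$\mathcal L(v\tilde v)=\tilde v\,\mathcal Lv+v\,(\mathcal L\tilde v+\tilde v)+2(\sigma-s)v'\tilde v'\ge0.\qquad\blacksquare$$

### A.2 Proof of Lemma 2

By induction on the history, we construct mass functions $\mu_s(a,b)=\Pr[A=a,K=b]$ that are smooth in $s\in[0,1-t)$. They satisfy (i), (ii) and two further properties.

- **(iv)** For $b\ne0$, we have $\mu_0(a,b)=0$, and $\partial_s\mu_s(a,b)/q(t+s)$ is nonnegative and nondecreasing. For $b=\mathbf 1_j$, this ratio is at least $p_jP_{z-y^j}(a)$.
- **(v)** The function $e^s\mu_s(a,0)$ is nondecreasing and convex.

Integrating (iv) gives (iii).

**Start.** Take $A=0$ and $K\sim\mathrm{Poi}(s\mathbf 1_j)$. For $b=m\mathbf 1_j$ with $m\ge1$, the ratio in (iv) is
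$$\frac{s^{m-1}(m-s)}{m!\,(1-s)}.$$
It is nonnegative and nondecreasing, and equals $1$ when $m=1$. The other properties are immediate.

**Grow.** Given the family $\mu$ before growth by $h$, define
$$\bar\mu_s(a,b)=\mu_{h+s}(a,b)-\mu_h(a,b)+P_{z+hp}(a)\,\mathbf 1\{b=0\}.$$
For $b\ne0$, this is nonnegative by (iv).

For $b=0$, property (i) gives $P_{z+hp}(a)\ge\mu_h(a,0)$. So $\bar\mu_s(a,0)$ equals $\mu_{h+s}(a,0)$ plus a nonnegative constant. This proves nonnegativity and (v).

By linearity, the law of $A$ under $\bar\mu_s$ is $P_z-P_z+P_{z+hp}$, and the law of $A+K$ is $P_{z+(h+s)p}-P_{z+hp}+P_{z+hp}$. This proves (i). Growth leaves $z-y^j$ unchanged, so (ii) follows by subtraction, and (iv) follows by shifting $s$.

**Merge.** Let $(A,K)$ be the sum of independent pairs with laws $\mu^1_{\alpha s}$ and $\mu^2_{(1-\alpha)s}$. Properties (i) and (ii) follow because independent Poisson intensities add.

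The function $e^s\mu_s(a,b)$ is the finite sum, over $a_1+a_2=a$ and $b_1+b_2=b$, of the products
$$\bigl[e^{\alpha s}\mu^1_{\alpha s}(a_1,b_1)\bigr]\cdot\bigl[e^{(1-\alpha)s}\mu^2_{(1-\alpha)s}(a_2,b_2)\bigr].$$
A factor with nonzero batch lies in $\mathcal C$, by (4) and Lemma 6(a). A factor with zero batch is nonnegative, nondecreasing and convex.

If $b=0$, both factors are of the second kind, and so is their product. This proves (v). If $b\ne0$, every product lies in $\mathcal C$ by Lemma 6(b). This proves the first part of (iv).

By monotonicity, it remains to check the last part of (iv) at $s=0$, where both batches vanish. For $j\in\operatorname{supp}p_1$,
$$\partial_s\mu_s(a,\mathbf 1_j)\big|_{s=0}\ge\alpha\,q(t)\,p_1(j)\,(P_{z_1-y^j}*P_{z_2})(a)=q(t)\,p_jP_{z-y^j}(a).$$
The case $j\in\operatorname{supp}p_2$ is symmetric. $\blacksquare$

### A.3 Proof of Lemma 3

By continuity, assume $s<1-t$. Take $(A,K)$ from Lemma 2 and an independent $R\sim\mathrm{Poi}(c)$. Then
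$$f(R+A+K)-f(R+A)\le\frac1\gamma\sum_j\bigl(K_j-\delta\,\mathbf 1\{K=\mathbf 1_j\}\bigr)f(j\mid R+A).$$
This is an equality when $K$ is a unit vector, and follows from (1) otherwise.

Take expectations. By (i), the left side becomes $G(c+z+sp)-G(c+z)$. Marginals are nonnegative, so (ii) and (iii) bound the right side by
$$\frac1\gamma\Bigl(s-\delta\int_t^{t+s}q\Bigr)\sum_jp_j\nabla_jG(c+z-y^j).$$
The prefactor equals $\Psi(t+s)-\Psi(t)$. $\blacksquare$

## Appendix B: Proofs for the Rounding Scheme

### B.1 Proof of Lemma 1

**Slack.** The residual $x-u$ is always nonnegative and vanishes outside the cells. Every cell has slack zero, since it is created with slack zero and receives deposit at rate $1$.

We claim that every nonempty $J\subseteq V$ has nonnegative slack. This holds initially. During a phase, the slack of a subset of a cell cannot decrease. If $J$ meets a cell $C$, submodularity of $r$ therefore gives
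$$\mathrm{sl}(J\cup C)\le\mathrm{sl}(J)+\mathrm{sl}(C)-\mathrm{sl}(J\cap C)\le\mathrm{sl}(J).$$
So it suffices to consider sets that split no cell. If such a set contains at most one cell, its slack does not decrease. Otherwise it is mergeable, and the phase ends before its slack becomes negative.

An unexhausted cell satisfies $r(C)-1+t=u(C)<x(C)\le r(C)$, so $t<1$. Hence $0<t^*\le1$. At time $t^*$ we have $u=x$.

**Contraction.** Suppose $j$ has positive residual at the start of the current phase. Define $y^j(t)$ as in (3), with upper limit $t$. This vector is at most $u$ and is supported in the current cell $C$ of $j$. We claim that
$$(u-y^j(t))(J)\le r(J)-1\qquad\text{whenever }j\in J\subseteq V.\tag{6}$$
This holds at time $0$, and merging does not affect it. During a phase, $u-y^j(t)$ is constant on $C$, so (6) persists for subsets of $C$. For general $J\ni j$, we use $\mathrm{sl}(J\cup C)\ge0=\mathrm{sl}(C)$ to get
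$$\begin{aligned}(u-y^j(t))(J)&=(u-y^j(t))(J\cap C)+u(J\cup C)-u(C)\\&\le r(J\cap C)-1+r(J\cup C)-r(C)\le r(J)-1.\end{aligned}$$
At time $t^*$, inequality (6) shows that $x-y^i$ vanishes at $i$ and belongs to $P(\mathcal M/i)$ for each $i\in Z$.

**Row sums.** A phase multiplies all residuals in a cell by a common factor. For $i\in Z$, this factor is positive in every phase before the last. Hence $\operatorname{supp}p_{C_t(i)}\subseteq Z$, and row $i$ of $Q$ sums to $\Psi(\tau t^*)\le\Psi(\tau)=1$.

**Running time.** The number of cells drops after each phase, so there are at most $n$ phases. A mergeable set containing $m(J)$ cells loses slack at rate $m(J)-1$. Steps 2 and 3 thus require minimizing $\mathrm{sl}(J)/(m(J)-1)$.

For fixed $\lambda$, minimizing $\mathrm{sl}(J)-\lambda(m(J)-1)$ takes one submodular minimization for each pair of cells forced into $J$. Each takes strongly polynomial time (Iwata et al., 2001). The discrete Newton method for the ratio needs $\mathcal O(n)$ values of $\lambda$, because its denominators are decreasing integers between $1$ and $n$. $\blacksquare$

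### B.2 Proof of Lemma 4

Let $z_C(t)$ be the vector deposited up to time $t$ by $C$ and by all earlier cells merged into it. At the start of each phase,
$$\bigl(\tau t,\ p_C,\ \tau z_C(t),\ (\tau y^j(t))_{j\in\operatorname{supp}p_C}\bigr)$$
is a history. Indeed, a phase that does not exhaust a cell leaves $p_C$ unchanged, so it is a Grow operation. A merger averages the vectors $p_C$ in proportion to their residual masses, so it is a sequence of Merge operations.

Fix $i\in Z$ and a phase $[t,t']$, and let $C$ be the cell of $i$ during that phase. The vector
$$c=x-\bigl(y^i-y^i(t)\bigr)-z_C(t)$$
is nonnegative, since the subtracted terms are disjoint portions of the total deposit $x$. Every $j\in\operatorname{supp}p_C$ shares the cell of $i$ from time $t$ onward, so $c+z_C(t)-y^j(t)=x-y^j$.

Put $w_j=\nabla_jG(\tau(x-y^j))\ge0$. Lemma 3, applied with $\tau c$ and $s=\tau(t'-t)$, gives
$$G\bigl(\tau(x-y^i+y^i(t'))\bigr)-G\bigl(\tau(x-y^i+y^i(t))\bigr)\le\bigl(\Psi(\tau t')-\Psi(\tau t)\bigr)\langle p_C,w\rangle.$$
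Summing over phases yields $G(\tau x)-G(\tau(x-y^i))\le(Qw)_i$. Since $\pi Q=\Psi(\tau t^*)\pi\le\pi$,
$$G(\tau x)\le\sum_i\pi_i\bigl[G(\tau(x-y^i))+w_i\bigr]=\mathbb E f(R+\mathbf 1_i).\qquad\blacksquare$$

### B.3 Proof of Theorem 3

By Lemma 1, CPR maintains $I\in\mathcal I$ and $x\in P(\mathcal M/I)$. It therefore reaches $x=0$ within $k$ steps.

The function $f(I\cup\cdot)$ is monotone and $\gamma$-weakly submodular, and none of the lemmas used normalization. By Lemma 4, the potential $\mathbb E f(I\cup R)$ with $R\sim\mathrm{Poi}(\tau x)$ does not decrease in expectation. It starts at $G(\tau x)$ and ends at $f(I)$. The optimality of $\tau$ was shown at the start of Section 3. $\blacksquare$

## Appendix C: Proofs of the Offline and Online Guarantees

### C.1 Proof of Lemma 5

By (1) and monotonicity, $\langle\nabla G(z),\mathbf 1_O\rangle\ge\gamma(f(O)-G(z))$. Hence
$$\frac d{ds}\bigl[e^{\gamma(s-\tau)}G(sx)\bigr]\ge e^{\gamma(s-\tau)}\bigl(\gamma f(O)+\langle\nabla G(sx),x-\mathbf 1_O\rangle\bigr).$$
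Integrate over $[0,\tau]$ and use $G(0)\ge0$. $\blacksquare$

### C.2 Proofs of Theorems 1 and 4

Suppose first that $\gamma$ is known. Since $\rho^*_\gamma\le\gamma$, the feedback $\tilde g_t$ lies in $[0,1]^U$. Its conditional mean $g_t$ is the vector $g(x_t)$ for the objective $f_t$. Theorem 3 and Lemma 5 give
$$\mathbb E f_t(S_t)\ge\rho^*_\gamma f_t(O)+\mathbb E\langle g_t,x_t-\mathbf 1_O\rangle.$$
Summing over $t$ and applying Fact 1 proves the regret bound.

For Theorem 1, we may assume $\gamma>\varepsilon$ and $f(U)>0$. By (1), $f(U)\le n\,\mathrm{OPT}/\gamma$. Run Algorithm 3 with $f_t=f/f(U)$ for $T=\lceil4k^2n^2\varepsilon^{-4}\log(en/k)\rceil$ rounds, and return the best $S_t$. Its expected value is at least
$$\rho^*_\gamma\,\mathrm{OPT}-2kf(U)\sqrt{\log(en/k)/T}\ge(\rho^*_\gamma-\varepsilon)\mathrm{OPT}.$$

Now suppose $\gamma$ is unknown. Write $\Psi_\gamma(t)=te^{-t}+t(1-e^{-t})/\gamma$. For $0<c\le1$,
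$$\Psi_{c\gamma}(ct)\le\Psi_\gamma(ct)/c\le\Psi_\gamma(t).$$
Thus $\tau_{c\gamma}\ge c\tau_\gamma$, and concavity of $1-e^{-v}$ gives
$$\rho^*_{c\gamma}\ge c^2\rho^*_\gamma\ge\rho^*_\gamma-2(\gamma-c\gamma).$$
Run one copy of the algorithm for each multiple of $\varepsilon/2$ in $(0,1]$. The largest guess not exceeding $\gamma$ is a valid submodularity ratio and loses at most $\varepsilon$ in the factor. Offline, return the best output and rescale $\varepsilon$. Online, choose among the copies by exponential weights, which adds regret $\mathcal O(\sqrt{T\log(2/\varepsilon)})$. $\blacksquare$

### C.3 Comparison with Earlier Ratios

Let $\gamma<1$ and $\kappa=\delta/\gamma$. For $t>0$,
$$t<\Psi(t)=t+\kappa t(1-e^{-t})<t+\kappa t^2<\frac{e^{2\kappa t}-1}{2\kappa}.$$
If $\tau'$ makes the last expression equal to $1$, then $\rho_\gamma=1-e^{-\gamma\tau'}$. The display gives $\tau'<\tau<1$, so $\rho_\gamma<\rho^*_\gamma<1-e^{-\gamma}$. As $\gamma\to0$, the equation $\Psi(\tau)=1$ gives $\tau\sim\sqrt\gamma$.

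## Appendix D: Proof of Theorem 2

Apart from $\gamma$, $\delta$, $\tau$ and $\rho^*_\gamma$, the notation in this appendix is local.

### D.1 A Scalar Inequality

**Lemma 7.** *Let $t,y\in[0,1]$, $a=e^{-t}$, $b=te^{-t}$ and $q=a-b$. Put $\bar y_0=\min\{y,a\}$, $\bar y_1=(y-1+b)_+$ and $z=by-\bar y_1$. Then*
$$(1-y)^\gamma e^{\gamma\delta z}\ge1-\frac{y-\delta\bar y_0+\delta\bar y_1}{1-\delta q}.$$

*Proof.* By continuity, assume $t>0$ and $y<1$. Note that $a+b\le1$.

On $[0,1-b]$, the left side is $((1-y)e^{\delta by})^\gamma$, which is concave. The right side is affine on $[0,a]$ and on $[a,1-b]$. Equality holds at $y=0$.

For $y=1-v$ with $v\le b$, the inequality reads
$$v^{-\delta}e^{\gamma\delta(1-b)v}\ge\frac{1+\delta}{1-\delta q},$$
and its left side decreases in $v$. It therefore suffices to check $y=a$ and $y=1-b$.

Both cases have the form $\psi(\delta)\ge0$, where
$$\psi(\delta)=-\delta\log v+\log(1-\delta q)-\log(1+\delta\kappa)+\delta(1-\delta)z.$$
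Here $(v,\kappa,z)$ equals $(1-a,\frac b{1-a},ab)$ in the first case and $(b,1,b(1-b))$ in the second.

We have $\psi(0)=0$. Also $\psi(1)$ equals $0$ in the first case and $\log\frac{1-a+b}{2b}\ge0$ in the second. Since $\psi''$ is decreasing, $\psi'$ is concave. So if $\psi'(0)\ge0$, then $\psi$ attains its minimum over $[0,1]$ at an endpoint. It remains to show that $\psi'(0)=-\log v-q-\kappa+z\ge0$.

In the first case, $\frac b{1-a}=\frac t{e^t-1}\le\sqrt a\le\frac38+\frac{2a}3$. Expanding the logarithm gives
$$\psi'(0)=-\log(1-a)-a-\frac{a^2b}{1-a}\ge a^2\Bigl(\frac18-\frac a3+\frac{a^2}4\Bigr)>0,$$
since the quadratic has negative discriminant.

In the second case, $\psi'(0)=-\log b-1-q+b(1-b)$.

- If $b\le0.3$, use $q\le1-2b$ to get $\psi'(0)\ge-\log b-2+3b-b^2$. This expression decreases on $(0,0.3]$ and exceeds $0.01$ at $b=0.3$.
- If $b>0.3$, then $t>0.45$ and $b(1-b)\ge0.21$. Moreover $-\log b-1=t-1-\log t\ge\frac12(1-t)^2$, while $q=(1-t)e^{-t}\le\frac12(1-t)^2+\frac12e^{-2t}$. Hence $\psi'(0)\ge0.21-\frac12e^{-0.9}>0$. $\blacksquare$

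### D.2 The Construction

Fix $\gamma\in(0,1)$ and $\varepsilon\in(0,1/4)$. We will choose a small $\zeta<\varepsilon/4$, then a large $N$, and finally let $k\to\infty$. Constants in $\mathcal O(\cdot)$ depend only on $\gamma$ and $\varepsilon$.

The matroid has $k$ blocks of size $N$, each with capacity one. Let $O$ be a base.

For $t\ge0$, put $\bar t=\min\{t,1\}$, $a(t)=e^{-\bar t}$ and $b(t)=\bar te^{-\bar t}$. The function $b$ is concave and continuously differentiable, with derivative $q=a-b\ge0$.

Take a set $S$ and a set of *marked* elements $M\in\{\varnothing,O\}$. A block is *empty* if $S$ misses it. It is *lone* if $S$ has exactly one element there and that element is unmarked. Let $\nu$ and $\sigma$ be the fractions of empty and lone blocks, and put
$$x=|S\setminus M|/k,\qquad y=|S\cap M|/k,\qquad X=x-\delta\sigma\ge\gamma x.$$
Define $t\ge0$ by
$$t-\delta(1-y)b(t)=X.\tag{7}$$
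The left side is convex in $t$, with derivative $L=1-\delta(1-y)q\in[\gamma+\delta b,1]$. Set
$$u_1=(1-y)^\gamma e^{-\gamma t},\qquad u_2=(1-y)^\gamma e^{-\gamma x},\qquad u_3=\nu^\gamma,\qquad u_4=\varepsilon,$$
and let
$$\Phi^M(S)=\mathbb E\max_l\,(u_l+\xi_l),$$
where the $\xi_l$ are independent and uniform on $[0,\zeta]$.

This smoothed maximum is convex and continuously differentiable in $u$. Its gradient $\omega$ is a probability vector supported on the *active* indices, meaning those with $u_l\ge\max_{l'}u_{l'}-\zeta$. An active index has $u_l\ge\varepsilon/2$.

Suppose index $1$ is active. Then $1-y$ is bounded below by a positive constant. Comparing with $u_2$ gives $t\le x+\mathcal O(\zeta)$. Using (7), and also comparing with $u_3$, we obtain
$$\sigma\ge(1-y)b-\mathcal O(\zeta),\qquad\nu\le a+\mathcal O(\zeta).\tag{8}$$

Adding $j\notin S$ raises $X$ by $d_j/k$. For unmarked $j$, the number $d_j$ is $\gamma$, $1+\delta$ or $1$, according as its block is empty, lone or neither. For marked $j$, it is $\delta$ if its block is lone and $0$ otherwise. The first-order decrease of an active $u_l$ is $D_l(j)/k$, where $D_4=0$ and the other rates are as follows.

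| | $j$ unmarked | $j$ marked |
|---|---|---|
| $D_1(j)$ | $\gamma u_1d_j/L$ | $\gamma u_1\bigl[\frac1{1-y}+\frac{d_j-\delta b}L\bigr]$ |
| $D_2(j)$ | $\gamma u_2$ | $\gamma u_2/(1-y)$ |
| $D_3(j)$ | $\gamma\nu^{\gamma-1}\mathbf 1\{\text{block empty}\}$ | $\gamma\nu^{\gamma-1}\mathbf 1\{\text{block empty}\}$ |

All entries are nonnegative. With $D^M_S(j)=\sum_l\omega_lD_l(j)$, we have
$$\Phi^M(S)-\Phi^M(S\cup\{j\})=\bigl(D^M_S(j)+o(1)\bigr)/k\tag{9}$$
as $k\to\infty$, uniformly in $S$ and $j$. Uniformity holds because the smoothed maximum ignores $u_l$ when $u_l<\varepsilon/2$. Where $u_l\ge\varepsilon/4$, its gradient in $(x,y,\nu,\sigma)$ is bounded and uniformly continuous.

### D.3 Bounding Joint Gains

Write $y_S=|S\cap O|/k$.

**Lemma 8.** *Let $A\subseteq B$, $m=|B\setminus A|/k$ and $M\in\{\varnothing,O\}$. Then*
$$\Phi^M(A)-\Phi^M(B)\le\frac1{\gamma k}\sum_{j\in B\setminus A}D^M_A(j)+\mathcal O(\zeta m),\tag{10}$$
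$$\Phi^\varnothing(A)-\Phi^O(B)\le\frac1{\gamma k}\sum_{j\in B\setminus A}D^\varnothing_A(j)+\mathcal O(\zeta m+y_A).\tag{11}$$

*Proof.* Unprimed quantities refer to $A$ and primed quantities to $B$, each with the marking shown on the left side. By convexity of the smoothed maximum, it suffices to prove, for each index $l$ active at $A$ and up to the stated error, that
$$1-u_l'/u_l\le R_l:=\frac1{\gamma ku_l}\sum_{j\in B\setminus A}D_l(j).$$

**Indices 3 and 4.** Index $4$ is trivial. For index $3$, we have $1-(\nu'/\nu)^\gamma\le(\nu-\nu')/\nu\le R_3$.

**Index 2.** In (10), put $\Delta=y'-y$ and $\theta=\Delta/(1-y)$. Then $1-u_2'/u_2\le\theta+x'-x=R_2$. In (11),
$$1-u_2'/u_2\le y'+|B\setminus(A\cup O)|/k=R_2+y_A.$$

**Index 1 in (10).** Define $\Delta$ and $\theta$ as above. Let $W$ be the sum of $d_j/k$ over unmarked $j\in B\setminus A$. Let $\Delta_1$ be the fraction of blocks that are lone in $A$ and receive a marked element.

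Each new unmarked element has $d_j\ge\gamma$, and has $d_j=1+\delta$ in a lone block. Checking block by block gives $X'-X\le W/\gamma+\delta\Delta_1$. Convexity in (7) then yields
$$\tilde L\,(t'-t)\le W/\gamma+\delta(\Delta_1-b\Delta),\qquad\tilde L=1-\delta(1-y')q\in[L,1].\tag{12}$$
Consequently,
$$\frac{u_1'}{u_1}\ge(1-\theta)^\gamma-\frac{W+\delta(\Delta_1-b\Delta)_+}L,\qquad R_1=\theta+\frac{W+\delta(\Delta_1-b\Delta)}L.$$
It remains to show that
$$\delta(b\Delta-\Delta_1)_+/L\le(1-\theta)^\gamma-(1-\theta)+\mathcal O(\zeta m).\tag{13}$$

If $\theta\le1-b$, we use $b\Delta-\Delta_1\le b\theta$. Otherwise $m\ge\Delta\ge(1-y)/2$ is bounded below by a constant. Since $\Delta_1\ge\sigma-(1-y')$, inequality (8) gives
$$b\Delta-\Delta_1\le(1-b)(1-\theta)+\mathcal O(\zeta)\le\theta(1-\theta)+\mathcal O(\zeta m).$$
In both cases, $(b\Delta-\Delta_1)_+\le\theta\min\{b,1-\theta\}+\mathcal O(\zeta m)$. As $L\ge\gamma+\delta b$, the left side of (13) is at most
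$$\frac{\delta\theta(1-\theta)}{1-\delta\theta}+\mathcal O(\zeta m).$$
Now (13) follows from $(1-\theta)^\delta\le1-\delta\theta$.

**Index 1 in (11).** Here $y=0$ and $L=1-\delta q$. Let $W$ be the sum of $d_j/k$ over $j\in B\setminus(A\cup O)$. Let $y_0$ and $y_1$ be the fractions of blocks whose element of $O$ lies in $B\setminus A$ and which are, respectively, empty and lone in $A$. Then
$$R_1=(W+y'-y_A-\delta y_0+\delta y_1)/L.$$

As before, $X'-X\le W/\gamma+\delta y_1$. For a block that meets $A\cap O$, this uses the fact that marking an element cannot raise the block's contribution to $X$. Hence (12) holds with $(\Delta_1,\Delta)=(y_1,y')$.

Take $\bar y_0$, $\bar y_1$ and $z$ from Lemma 7, applied at $(\bar t,y')$. We have $y_0\le\min\{y',\nu\}$ and $y_1\ge\sigma-y_A-(1-y')$. So (8) gives
$$y_0\le\bar y_0+\mathcal O(\zeta m+y_A),\qquad y_1\ge\bar y_1-\mathcal O(\zeta m+y_A).\tag{14}$$
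The errors have this form because (8) is needed only when $y'\ge1/e$, and $y'\le m+y_A$.

Put $w=(W+\delta(y_1-\bar y_1)_+)/L$. Since $z\ge0$ and $\tilde L\in[L,1]$, inequality (12) gives $\gamma(t'-t)\le w-\gamma\delta z$. Since $z\le y'$, we also have $(1-y')^\gamma e^{\gamma\delta z}\le1$. Lemma 7 now yields
$$1-\frac{u_1'}{u_1}\le1-(1-y')^\gamma e^{\gamma\delta z}+w\le\frac{W+y'-\delta\bar y_0+\delta\max\{y_1,\bar y_1\}}L.$$
By (14), this is at most $R_1+\mathcal O(\zeta m+y_A)$. $\blacksquare$

### D.4 The Hard Objective

Put $\eta=1/\log(1/\zeta)\ge\zeta$ and $\lambda_S=(1+\eta\log y_S)_+$. Thus $\lambda_S=0$ when $y_S\le\zeta$, and $\lambda_O=1$. Define
$$\Phi(S)=(1-\lambda_S)\Phi^\varnothing(S)+\lambda_S\Phi^O(S),\qquad f_O(S)=\Phi(\varnothing)-\Phi(S)+\varepsilon|S|/k.$$

We verify that $f_O$ is monotone and satisfies (1). Fix $A\subseteq B$, let $m=|B\setminus A|/k$, and put $D=(1-\lambda_A)D_A^\varnothing+\lambda_AD_A^O\ge0$. Then
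$$\begin{aligned}\Phi(A)-\Phi(B)={}&(1-\lambda_B)\bigl[\Phi^\varnothing(A)-\Phi^\varnothing(B)\bigr]+\lambda_A\bigl[\Phi^O(A)-\Phi^O(B)\bigr]\\&+(\lambda_B-\lambda_A)\bigl[\Phi^\varnothing(A)-\Phi^O(B)\bigr].\end{aligned}$$
Since $\lambda_B\ge\lambda_A$ and $(\lambda_B-\lambda_A)y_A\le\eta m$, Lemma 8 gives
$$f_O(B)-f_O(A)\le\frac1{\gamma k}\sum_{j\in B\setminus A}D(j)+\bigl(\varepsilon+\mathcal O(\eta)\bigr)m.\tag{15}$$

Next, marking $O$ lowers $x$ and $X$ by at most $y_S$, and lowers $t$ by at most $2y_S/\gamma$. Hence $\Phi^O(S)\le\Phi^\varnothing(S)+\mathcal O(y_S)$. For $S=A\cup\{j\}$ and $k\ge1/\zeta$, we have $(\lambda_S-\lambda_A)y_S\le2\eta/k$. The change in $\lambda$ therefore costs at most $\mathcal O(\eta/k)$ in the marginal of $j$, and (9) gives
$$f_O(j\mid A)\ge\bigl(D(j)+\varepsilon-\mathcal O(\eta)-o(1)\bigr)/k.\tag{16}$$

Combining (15) and (16),
$$\sum_{j\in B\setminus A}f_O(j\mid A)-\gamma\bigl(f_O(B)-f_O(A)\bigr)\ge\bigl(\delta\varepsilon-\mathcal O(\eta)-o(1)\bigr)m.$$
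For sufficiently small $\zeta$ and large $k$, both this expression and (16) are nonnegative. So $f_O$ is normalized, monotone and $\gamma$-weakly submodular.

### D.5 The Gap and the Query Bound

We have $1\le\Phi(\varnothing)\le1+\zeta$ and $\Phi(O)\le\varepsilon+\zeta$. Thus $f_O(O)\ge1-\zeta$, and every independent set has value at most $2$.

If $S$ is independent and $y_S\le\zeta$, then $\Phi(S)=\Phi^\varnothing(S)$. With no marks, $x=\sigma\le1$, so $X\le\gamma$. By (7) and the definition of $\tau$, this gives $t\le\tau$. Therefore
$$f_O(S)\le\rho^*_\gamma+\zeta+\varepsilon.\tag{17}$$

Since $t\ge X\ge\gamma x$, there is a constant $C>1$ such that $|S|\ge Ck$ forces $u_1,u_2<\varepsilon/2$ under both markings. In that case $\Phi^O(S)=\Phi^\varnothing(S)$.

Call $S$ *revealing* if $|S|<Ck$ and $y_S>\zeta$. On every other set, $f_O$ agrees with
$$f_{\mathrm{sym}}(S)=\Phi^\varnothing(\varnothing)-\Phi^\varnothing(S)+\varepsilon|S|/k,$$
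which does not depend on $O$.

Choose $O$ uniformly among the bases and take $N=\lceil2eC/\zeta\rceil$. For a fixed $S$ with $|S|<Ck$, the count $|S\cap O|$ is a sum of independent indicators with mean below $Ck/N$. By the Chernoff bound, $S$ is revealing with probability at most $(eC/(N\zeta))^{\zeta k}\le2^{-\zeta k}$.

Consider an algorithm that makes at most $2^{\zeta k/2}$ queries. Fix its random bits and answer its queries with $f_{\mathrm{sym}}$. With probability $1-o(1)$ over $O$, neither a query nor the output is revealing. On that event the run against $f_O$ is identical, and its output satisfies (17).

Averaging over the random bits, some $O$ has expected output value at most $\rho^*_\gamma+\zeta+\varepsilon+o(1)$, while $\mathrm{OPT}\ge1-\zeta$. Since $n=Nk$ with $N$ constant, rescaling $\varepsilon$ proves Theorem 2. $\blacksquare$
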